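\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hh}{\mathcal{H}^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title[Barenblatt's energy in plane elasticity]{Existence of minimizers for Barenblatt's cohesive fracture energy in plane elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the energy of a planar, linearly elastic body with cohesive opening cracks attains its minimum in $SBD$. The crack is free, and the cohesive law has finite strength, no activation threshold, and quadratic softening at the origin. Such an energy is not lower semicontinuous, because fine arrays of cracks converge to a diffuse inelastic strain. We show that minimizers of the correspondingly extended energy have no diffuse part, either absolutely continuous or of Cantor type. For opening cracks in the plane, this is the vectorial form of a property which Dal Maso and Garroni conjectured for antiplane shear. The proof is a multiscale analysis of convex Airy functions on thin parallelograms.
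\end{abstract}
\maketitle

\section{Introduction}

In the cohesive theory of {\sc Barenblatt} \cite{Bar}, the two faces of a crack attract each other, and the surface energy is a concave function $g$ of the opening. This function vanishes at zero, and its slope $g'(0)$, the strength of the material, is finite. The first question about the resulting variational model is whether it has a minimizer when the crack is not prescribed. We answer it for opening cracks in plane linearized elasticity.

\textbf{Background:} {\sc Friedrich, Perugini, and Solombrino} \cite{FPS} developed a lower semicontinuity theory for surface energies in linearized elasticity. It yields minimizers for functionals such as
\[
u\mapsto\int_\Omega|e(u)|^2\dd x+\int_{J_u}\big(1+\min\{|[u]|,M\}\big)\dd\mathcal H^{d-1}+\int_\Omega\Psi(|u|)\dd x .
\]
The constant $1$ is an \emph{activation threshold}. It bounds the measure of the jump set, and both compactness and lower semicontinuity depend on this bound. Barenblatt's law has no threshold. Many cracks of small opening then produce a finite stretch at a cost which is linear in the stretch. Lower semicontinuity fails, and relaxation leads to a model with diffuse plastic strain \cite{BBB}. The original problem can be solvable only if some minimizer of the relaxed one makes no use of this strain.

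In dimension one this was proved by {\sc Braides, Dal Maso, and Garroni} \cite{BDG}. {\sc Dal Maso and Garroni} \cite{DG} conjectured the same for scalar displacements in every dimension, and excluded plastic strain on open sets where the minimizer is of class $C^1$. The regularity theory of \cite{CCF} concerns a prescribed crack plane. The recent theory of cohesive evolutions of {\sc Crismale and Friedrich} \cite{CF} keeps the threshold, and describes $SBV$ regularity without it as out of reach beyond dimension one. We know of no existence theorem for a free crack in linearized elasticity with finite strength and no threshold.

\textbf{Setting of the paper:} We consider $\Omega\subset\R^2$, an arbitrary elasticity tensor $\C$, Dirichlet conditions, and
\begin{equation}\label{eq:E}
\mathcal E(u)=\frac12\int_\Omega\C e(u):e(u)\dd x+\int_{J_u}g(\beta_u)\dd\Hh,\qquad [u]=\beta_u\nu_u,\quad\beta_u>0 .
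\end{equation}
The constraint says that cracks open without interpenetration and without sliding. This is the mode for which cohesive laws were introduced in \cite{Bar,HMP}. Limits of crack arrays are described by a positive semidefinite measure $p$, as for masonry-like materials \cite{GG}.

\textbf{Results of the paper:} If $s-g(s)$ is comparable to $s^2$ near the origin, then $\mathcal E$ has a minimizer in $SBD$, minimizing sequences have strongly convergent strains up to subsequences, and the principal stresses of a minimizer never exceed the strength (Theorem \ref{thm:exist}). This follows from Theorem \ref{thm:main}: for every minimizer of the extended problem, $p$ is concentrated on the jump set. No regularity of the minimizer is assumed. Sliding cracks and higher dimensions are not covered.

As in \cite{DG}, the mechanism is that gathering a diffuse slip into one crack of opening $s$ saves surface energy of order $s^2$. The difficulty is to do this at a smaller elastic cost. Truncations are not available for the symmetric gradient. Moreover, the existing cracks may be dense, and those with opening much larger than $s$ must be avoided. Our argument has three parts.

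First, minimality produces, for any finite family of trial cracks, a nearby equilibrated stress which stays quantitatively below the strength along them. It is described by a convex Airy function.

Second, we follow the diffuse strain through nested parallelograms whose slope and eccentricity adapt to $p$. In each of them we estimate differences of the stress, in the spirit of \cite{BF}. The decisive point is a decay faster than linear in the thickness. Near equibiaxial tension we obtain it by testing with the square root of an averaged stress, and otherwise by exploiting the bending of thin layers.

Third, after sufficiently many refinements the stress is closer to the strength along the axes of the parallelograms than the first part allows.

\textbf{Organization of the paper and notation:} Section \ref{sec:main} contains the results and Section \ref{sec:stress} the construction of stress fields. The refinement step is stated in Section \ref{sec:box} and proved in Section \ref{sec:est}. In Section \ref{sec:proof} we iterate it.

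Subscripts denote entries of vectors and matrices, and partial derivatives of scalar functions. We set $Q_r=(-r,r)^2$ and write $|B|$ for Lebesgue measure. From \cite{ACD,Tem} we use the following facts on $BD$ in bounded Lipschitz subsets of the plane. The embedding into $L^1$ is compact, and $\|u\|_{L^2}\le C|Eu|$ modulo rigid motions. The measure $Eu$ splits into $e(u)\dd x$, the jump part $[u]\odot\nu_u\,\Hh|_{J_u}$, and a Cantor part which vanishes on sets that are $\sigma$-finite for $\Hh$. Finally, $\langle Eu\,\xi,\xi\rangle$ and its jump part are obtained by integrating the corresponding derivatives of the slices of $\langle u,\xi\rangle$ in direction $\xi$.

\section{Setting and main results}\label{sec:main}

\subsection{The model}
Let $\Omega\subset\R^2$ be open, bounded and Lipschitz, let $\C$ be a symmetric positive definite map of $\R^{2\times2}_{\rm sym}$, and let $u_0\in H^1(\R^2;\R^2)$ have compact support. We normalize the strength to $1$. We assume that $g\colon[0,\infty)\to[0,\infty)$ is concave and nondecreasing, and that for some $0<c_g\le C_g$
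\begin{equation}\label{eq:g}
c_gs^2\le\gamma(s):=s-g(s)\le C_gs^2\qquad\text{for }0\le s\le1 .
\end{equation}
Examples are $1-e^{-s}$, $s/(1+s)$, and linear softening. The function $\gamma$ is convex, nondecreasing, superadditive, $1$-Lipschitz, and comparable to $\min\{s,s^2\}$. Its right derivative $\omega$ satisfies $0\le\omega(s)\le\min\{1,Cs\}$.

We call $u\in SBD(\R^2)$ \emph{admissible} if $u=u_0$ a.e.\ outside $\Omega$ and $[u]=\beta_u\nu_u$ with $\beta_u>0$ on $J_u$. As usual, cracks may lie on $\partial\Omega$.

\begin{theorem}[Existence of minimizers]\label{thm:exist}
The energy \eqref{eq:E} attains its minimum among admissible functions. Every minimizer satisfies $\C e(u)\le\Id$ a.e.\ in $\Omega$. Every minimizing sequence has a subsequence which converges to a minimizer $u$ in $L^1$, with $e(u_n)\to e(u)$ in $L^2$.
\end{theorem}

Let $\mathcal P$ be the set of pairs $(u,p)$ such that $u\in BD(\R^2)$ equals $u_0$ outside $\Omega$, $p$ is a positive semidefinite measure on $\overline\Omega$, and $e:=Eu-p\in L^2$. The matrix $a\odot\nu$ is positive semidefinite only if $a\in[0,\infty)\nu$. Hence the restriction of $p$ to $J_u$ has the form $p^j=\beta_u\nu_u\otimes\nu_u\,\Hh|_{J_u}$. We extend $\mathcal E$ by
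\begin{equation}\label{eq:F}
\begin{split}
\mathcal F(u,p)&=\frac12\int_\Omega\C e:e\dd x+\tr p(\overline\Omega)-\int_{J_u}\gamma(\beta_u)\dd\Hh\\
&=\int_\Omega\Big(\frac12\C e:e-\tr e\Big)\dd x-\int_{J_u}\gamma(\beta_u)\dd\Hh+\text{const}.
\end{split}
\end{equation}
The second line uses $Eu(\R^2)=0$. If $u$ is admissible with finite energy, then $\mathcal F(u,p^j)=\mathcal E(u)$.

\begin{theorem}[Absence of diffuse strain]\label{thm:main}
If $(u,p)$ minimizes $\mathcal F$ on $\mathcal P$, then $p=p^j$. In particular, $u$ is admissible and $e=e(u)$.
\end{theorem}

\begin{remark}
Some softening is necessary. If $\gamma\equiv0$ and $e(u_0)=\C^{-1}\Id+B$ in $\Omega$ with $B\ge0$, then \eqref{eq:F} shows that $(u_0,B\dd x|_\Omega)$ is a minimizer.
\end{remark}

\subsection{Compactness and lower semicontinuity}

\begin{lemma}\label{lem:lsc}
If $\mathcal F(u_n,p_n)$ is bounded, then along a subsequence $u_n\to u$ in $L^1$, $e_n\rightharpoonup e$ in $L^2$, and $p_n\overset{*}{\rightharpoonup}p$, where $(u,p)\in\mathcal P$ and
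\[
\limsup_n\int_{J_{u_n}}\gamma(\beta_{u_n})\dd\Hh\le\int_{J_u}\gamma(\beta_u)\dd\Hh .
\]
In particular, $\mathcal F$ has a minimizer.
\end{lemma}

\begin{proof}
Since $\gamma(s)\le s$, the strains $e_n$ are bounded in $L^2$. Then $Eu_n(\R^2)=0$ bounds $p_n$, and compactness follows.

\emph{Step 1: Slices.} Fix a unit vector $\xi$. Put $a=|\langle\nu_u,\xi\rangle|$ and $\Gamma_\xi(u)=a\gamma(a\beta_u)\Hh|_{J_u}$. We claim that every weak* limit of $\Gamma_\xi(u_n)$ is at most $\Gamma_\xi(u)$.

Let $0\le\phi\in C^1_c$. Then $\int\phi\dd\Gamma_\xi(u)$ is the integral over the slices $w$ of $\sum\phi\,\gamma([w])$. On a line, suppose that $w_n\to w$ in $L^1$ and $w_n'=\epsilon_n+m_n$, with $m_n\ge0$ and $\epsilon_n$ bounded in $L^2$. Any weak* limit $m$ of $m_n$ has atoms $[w]$. By superadditivity, $\sum_I\gamma([w_n])\le\gamma(m_n(I))$ on each interval $I$. Using fine partitions and $\gamma(s)=o(s)$, we get $\limsup_n\sum\phi\gamma([w_n])\le\sum\phi\gamma([w])$.

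For $r>0$, the quantities $\int\phi\dd w_n'-\sum\phi\gamma([w_n])+r\int\epsilon_n^2$ are bounded from below, uniformly in the line. We apply Fatou's lemma to them and let $r\to0$. This proves the claim.

\emph{Step 2: Conclusion.} Let $\Gamma$ be a weak* limit of $\gamma(\beta_{u_n})\Hh|_{J_{u_n}}$. As $\gamma(2s)\le C\gamma(s)$, we have $\Gamma\le C(\Gamma_{e_1}(u)+\Gamma_{e_2}(u))$. Thus $\Gamma$ has a density with respect to $\Hh|_{J_u}$. The inequality $\gamma(\beta)\le a\gamma(a\beta)+2\beta(1-a^2)$ gives $\Gamma\le\Gamma_\xi(u)+2\langle p\,\xi^\perp,\xi^\perp\rangle$. The density is therefore at most $\gamma(\beta_u)+2\beta_u\langle\nu_u,\xi^\perp\rangle^2$ for all $\xi$ in a countable dense set, and so at most $\gamma(\beta_u)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
By Lemma \ref{lem:lsc} and Theorem \ref{thm:main}, $\min\mathcal F=\min\mathcal E$, and the minimizers coincide. The stress bound is part of Proposition \ref{prop:stress}(i) below. Along a minimizing sequence, both integral terms in the second line of \eqref{eq:F} are lower semicontinuous, so both converge. This gives strong convergence of the strains.
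\end{proof}

\section{Stress fields associated to a minimizer}\label{sec:stress}

From now on $(u,p)$ is a fixed minimizer of $\mathcal F$, and
\[
S_0=\Id-\C e,\qquad\mu=\omega(\beta_u)\beta_u\,\Hh|_{J_u}.
\]
A \emph{stress field} is a divergence-free, positive semidefinite $S\in L^2(\Omega;\R^{2\times2}_{\rm sym})$. Locally $S=\cof\nabla^2\psi$ with $\psi$ convex, that is, $S_{11}=\psi_{22}$, $S_{22}=\psi_{11}$, $S_{12}=-\psi_{12}$. Let $S^r$ and $p^r$ denote mollifications. Since $u\in L^2$, the nonnegative functions $S^r:p^r$ converge as $r\to0$ to the measure
\[
(S:p)(\phi)=-\int S:(\phi\,e+u\odot\nabla\phi)\dd x,\qquad\phi\in C^1_c(\Omega).
\]
This is the usual duality between stress and strain \cite{KT}. The \emph{defect} of $S$ is the measure
\[
\mathfrak d_S=\big((S:p)-\mu\big)^++|S-S_0|^2\dd x .
\]

\begin{proposition}[Stress fields]\label{prop:stress}
{\rm(i)} $S_0$ is a stress field with zero defect.

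{\rm(ii)} Let $\Sigma_i\subset\Omega$ be finitely many disjoint closed segments with normals $\nu_i$. Let $\beta_i\colon\Sigma_i\to[0,H]$ be Lipschitz and zero at the endpoints. Put $\mathcal G_i=\int_{\Sigma_i}\beta_i^2\dd\Hh$ and $\mathcal G=\sum_i\mathcal G_i$. For every $\kappa>0$ there is a stress field $S$ with $\mathfrak d_S(\Omega)\le C_H\kappa^2\mathcal G$ such that, for every set $I$ of indices,
\begin{equation}\label{eq:large}
\sum_{i\in I}\lim_{r\to0}\int_{\Sigma_i}\beta_i\langle S^r\nu_i,\nu_i\rangle\dd\Hh\ge\kappa\sum_{i\in I}\mathcal G_i-C_H\kappa^2\mathcal G .
\end{equation}
\end{proposition}

\begin{proof}
Put $p_i=\beta_i\nu_i\otimes\nu_i\,\Hh|_{\Sigma_i}$. Consider the convex set of triples $z=(\dot e,\dot p,a)$, with $\dot e\in L^2(\Omega)$, $\dot p$ a measure on $\Omega$, $p+\dot p\ge0$, and $a_i\in[0,1]$, for which $\dot e+\dot p+\sum a_ip_i=Ew$ for some $w\in BD$ compactly supported in $\Omega$. Let $\dot\beta$ be the density of $\tr\dot p$ on $J_u$, and set
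\[
\|\dot e\|^2=\int\C\dot e:\dot e,\qquad L(z)=-\int S_0:\dot e-\int_{J_u}\omega(\beta_u)\dot\beta-\kappa\sum a_i\mathcal G_i .
\]
Compare $(u,p)$ with $(u+w,p+\dot p+\sum a_ip_i)$. Superadditivity and convexity of $\gamma$ give
\[
\tfrac12\|\dot e\|^2+L(z)\ge\sum_i\int_{\Sigma_i}\gamma(a_i\beta_i)-\kappa\sum_ia_i\mathcal G_i\ge\sum_i(c_Ha_i^2-\kappa a_i)\mathcal G_i .
\]
Hence the infimum $-D$ of the left-hand side satisfies $0\le D\le C_H\kappa^2\mathcal G$. Along a minimizing sequence $z_n$, uniform convexity gives $\dot e_n\to\dot e_\infty$ in $L^2$. Test with $(1-s)z_n+sz$, and let $n\to\infty$ and then $s\to0$. With $S=S_0-\C\dot e_\infty$ we obtain, for every $z$,
\begin{equation}\label{eq:VI}
-\int S:\dot e-\int_{J_u}\omega(\beta_u)\dot\beta-\kappa\sum a_i\mathcal G_i\ge\tfrac12\|\dot e_\infty\|^2-D .
\end{equation}

The choice $z=0$ bounds $S-S_0$. The choice $(e(w),0,0)$ with $w\in C_c^\infty$ shows $\operatorname{div}S=0$. The choice $(-B,B,0)$ with $0\le B\in L^2$ shows $S\ge0$. Taking $w=-\phi u$, $\dot p=-\phi p$, $a=0$, where $0\le\phi\le1$, gives $(S:p)(\phi)\le\mu(\phi)+D$. This proves the bound on the defect.

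Finally, there are compactly supported $w_i$ with $Ew_i=p_i-f_i$ and $f_i\in L^2$. Since $\int S^r:Ew_i=0$, the $i$-th limit in \eqref{eq:large} exists and equals $\int S:f_i$. Now insert $\dot e=-\sum_If_i$, $\dot p=0$, $a=\chi_I$ in \eqref{eq:VI}. Part (i) is the case without segments, where $D=0$.
\end{proof}

\section{Boxes and their refinement}\label{sec:box}

\subsection{Definitions}
Let $\pi=p_{22}$ and $p_\theta=p_{11}+2\theta p_{12}+\theta^2p_{22}$. We fix parameters $\kappa\in(0,1)$ and $t_*>0$, and put
\[
\mathfrak m=\tr p+\kappa^{-2}\tr p^j .
\]
A \emph{box} with half-length $\ell$, half-thickness $t$ and slope $\theta$ is a set
\[
R=\{x_R+\ell y_1(1,\theta)+ty_2e_2:\ y\in[-1,1)^2\}.
\]
We write $rR$ for its concentric dilates, and we always assume $30R\subset\subset\Omega$ and $\pi(R)>0$. With a small absolute constant $\epsilon>0$, chosen in Section \ref{sec:est}, we define
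\begin{equation}\label{eq:param}
\alpha=\frac t\ell,\quad\lambda=\frac{\pi(R)}{|R|},\quad T=\frac t{t_*},\quad P=\kappa^{3/2}\,t\,T^{1/20},\quad N=\min\{T,1/P\}^{\epsilon}.
\end{equation}
The \emph{core} of $R$ is $R^\circ=(1-1/N)R$. The \emph{optimal slope} $\theta^*$ minimizes $\theta\mapsto p_\theta(10R)$, and we set $s=p_{\theta^*}(10R)/\pi(R)$. Note that
\begin{equation}\label{eq:pyth}
p_\theta(10R)=p_{\theta^*}(10R)+(\theta-\theta^*)^2\pi(10R).
\end{equation}
Primes and subscripts indicate the same quantities for other boxes.

The number $\lambda^2P$ will bound the energy density of the stress fluctuations in $R$, while $\lambda^2t$ is the density gained by opening a crack along its axis. Their ratio becomes small when $T$ is of order one.

\begin{definition}
A box is \emph{regular} if $P\le\kappa^2$ and
\begin{equation}\label{eq:reg}
\mathfrak m(30R)\le N^4\pi(R),\qquad p_\theta(30R)\le10^{-4}\alpha^2\pi(R),\qquad P^{1/4}\le\alpha\le N^{1000}.
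\end{equation}
For a stress field $S$ let $b=\fint_{10R}S_{11}$ and $n=(-\theta^*,1)$. Consider the following conditions.
\begin{itemize}
\item[(C1)] $\fint_{10R}\langle Sn,n\rangle+bs\le\Theta\lambda P$.
\item[(C2)] $\fint_{10R}|S-S^a|^2\le\Theta\lambda^2P$ for some affine symmetric field $S^a$ with $\partial_2S^a_{11}=0$.
\item[(C3)] $b\alpha^2\le\Theta\lambda P$ or $\alpha^4\le N^{1000}P$.
\end{itemize}
We call $S$ \emph{controlled} in $R$ if they hold with $\Theta=4$, and \emph{strictly controlled} if they hold with $\Theta=1$. We say that $S$ has \emph{small defect} in $R$ if $\mathfrak d_S(10R)\le T^{-1/40}\lambda^2P|R|$.
\end{definition}

In a regular box, \eqref{eq:pyth} gives $|\theta^*|\le N^2$, $|\theta-\theta^*|\le\alpha/100$, and $s\le\alpha^2$.

\begin{proposition}[Refinement]\label{prop:step}
There is $N_0=N_0(\C,g)$ with the following property. Let $R$ be regular, with $N\ge N_0$ and $\mathfrak m(R)\le N\pi(R)$, and let $S_0$ be controlled in $R$. Then there is a finite family of disjoint regular boxes $R'$, the \emph{children} of $R$, such that:
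\begin{itemize}
\item[(i)] The dilates $30R'$ lie in $R$ and have overlap bounded by an absolute constant. The cores of the children cover $R^\circ$ up to $\pi$-measure $N^{-1/3}\pi(R)$.
\item[(ii)] The ratio $h=t'/t$ satisfies $\max\{P,1/T\}^{1/3}\le h\le\frac12$ and $h\lambda\le\lambda'\le h^{-1-1/200}\lambda$.
\item[(iii)] If $S$ is controlled and has small defect in $R$, then the children in which $S$ is not strictly controlled have total $\pi$-measure at most $N^{-1/3}\pi(R)$.
\end{itemize}
\end{proposition}

It is important that the children do not depend on $S$. By (ii), $T'\ge T^{1/2}$, $P'\ge P^2$, and $N^{1/2}\le N'\le N^2$.

\subsection{Normalized variables}
In this subsection, $\lesssim$ means an inequality up to a factor $N^C$ with $C$ absolute, and $\approx$ means $\lesssim$ in both directions. Constants depending on $\C$ and $g$ are absorbed by taking $N$ large.

Let $R$ be regular, and let $A$ be the matrix with columns $\ell(1,\theta^*)$ and $te_2$. We substitute $x=x_R+Ay$ and replace $u,p,S$ by
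\[
\frac{A^Tu}{\lambda t^2},\qquad\frac{A^TpA}{\lambda t^2},\qquad\frac{t^2A^{-1}SA^{-T}}{\lambda P},
\]
keeping the names. Measures are transformed like their densities. The new entries $p_{11},p_{22},S_{11},S_{22}$ are the old quantities
\[
\frac{p_{\theta^*}}{\lambda\alpha^2},\qquad\frac\pi\lambda,\qquad\frac{\alpha^2S_{11}}{\lambda P},\qquad\frac{\langle Sn,n\rangle}{\lambda P}.
\]
Energy densities are divided by $\lambda^2P$. We have $R\subset Q_2$ and $Q_9\subset10R$. The tensor $\C^{-1}$ becomes a tensor $\mathcal A$ with
\begin{equation}\label{eq:A}
|B|_*^2:=\mathcal AB:B\approx\eps\,(B_{11}^2+\alpha^2B_{12}^2+\alpha^4B_{22}^2),\qquad\eps:=P/\alpha^4\le1 .
\end{equation}
Note that $\eps\alpha^2\le P^{1/2}$ and $\eps\alpha^4=P$. Up to a constant matrix,
\begin{equation}\label{eq:sys}
Eu=p-\mathcal AS+\mathcal A(S-S_0).
\end{equation}
Affine symmetric fields are strains of quadratic maps, so we may add them to \eqref{eq:sys} after modifying $u$. Every strain $E$ satisfies
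\begin{equation}\label{eq:comp}
\int E:\cof\nabla^2\varphi=0\qquad\text{for }\varphi\in C^2_c .
\end{equation}
Let $\Lambda=\Lambda(S)=b\alpha^2/(\lambda P)$. If $S$ is controlled, then $\int_{Q_9}S_{11}\lesssim\Lambda$ and
\begin{equation}\label{eq:hyp}
\tr p(Q_9)+\Lambda p_{11}(Q_9)+\int_{Q_9}\big(S_{22}+|S-S^a|_*^2\big)\lesssim1,\qquad\Lambda\le4\ \text{ or }\ \eps\ge N^{-1000}.
\end{equation}

\begin{lemma}[Integrals on lines]\label{lem:lines}
Let $R$ be regular and let $S_0$ be controlled in $R$. In normalized variables:
\begin{itemize}
\item[(i)] $p_{22}(I\times(-2,2))\lesssim|I|$ for each interval $I\subset(-2,2)$ with $|I|\ge P$;
\item[(ii)] $\mu(Q_8)\lesssim T^{-1/20}$;
\item[(iii)] if $S$ is controlled, then $\int_{-8}^8S_{22}\dd y_1\lesssim1$ for a.e.\ $y_2\in(-8,8)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $0\le\chi\in C_c^\infty(-9,9)$ equal $1$ on $(-8,8)$. We may write $Eu=p-\tilde e$ with $\tilde e=\mathcal A(S_0-S_0^a)$. By \eqref{eq:A} and \eqref{eq:hyp}, $|Eu|(Q_9)\lesssim1$, $\|\tilde e_{11}\|_{L^2}^2\lesssim\eps$, and $\|\tilde e_{22}\|^2_{L^2}\lesssim P$.

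By \eqref{eq:comp}, $y_1\mapsto\int\chi(y_2)(Eu)_{22}\dd y_2$ has $BV$ norm $\lesssim1$. Hence the projection of $p_{22}|_{Q_8}$ on the first axis has density $\lesssim1+\int|\tilde e_{22}|\dd y_2$. This gives (i).

The sum $J_2(y_1)$ of the jumps of $u_2$ on a vertical section of $Q_8$ is bounded by this density. Therefore $\int J_2^2\lesssim p^j_{22}(Q_8)+P\lesssim\kappa^2$. In the same way, the sums $J_1$ of the jumps of $u_1$ on horizontal sections satisfy $\int J_1^2\lesssim p^j_{11}(Q_8)+\eps\lesssim\kappa^2\alpha^{-2}+\eps$. In the original variables,
\[
\omega(\beta_u)\beta_u\lesssim\beta_u^2\big(|\langle\nu_u,e_2\rangle|^3+|\langle\nu_u,(1,\theta^*)\rangle|^3\big).
\]
By the area formula, the original measure $\mu$ of the set corresponding to $Q_8$ is
\[
\lesssim\lambda^2t^2\ell\Big(\int J_2^2+\alpha^3\int J_1^2\Big)\lesssim\lambda^2t|R|\,(\kappa^2+P^{3/4})\lesssim T^{-1/20}\lambda^2P|R| .
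\]
This is (ii).

For (iii), \eqref{eq:hyp} provides an affine function $l(y_1)$ with $\|S_{11}-l\|_{L^1(Q_9)}\lesssim1$. As $\partial_{22}S_{22}=\partial_{11}(S_{11}-l)$, the function $y_2\mapsto\int\chi(y_1)S_{22}\dd y_1$ has $W^{2,1}$ norm $\lesssim1$.
\end{proof}

\section{Estimates in a single box}\label{sec:est}

Let $R$ be as in Proposition \ref{prop:step}, and let $S$ be controlled with small defect. We work in normalized variables. Given a large absolute integer $n_0$, set $K_1=N^{1000}$ and $K_2=K_1^{10^7n_0}$. We distinguish two cases:
\begin{itemize}
\item[(U)] (uniaxial) $\Lambda(S_0)\ge K_2$; we put $K=K_1$;
\item[(B)] (nearly equibiaxial) $\Lambda(S_0)<K_2$; we put $K=K_2$.
\end{itemize}
In both cases let
\[
k=K^{-n_0},\qquad\delta=k^{1000}.
\]
From now on, $\lesssim$ allows a factor $K^C$, where $C$ is absolute and independent of $n_0$. We fix $n_0$ so that all the factors $K^C$ below are at most $k^{-1/1000}$. We then fix $\epsilon$ in \eqref{eq:param} so small that, in both cases,
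\begin{equation}\label{eq:tiny}
\max\{P,T^{-1/40}\}\le\delta^{1000}.
\end{equation}
By Lemma \ref{lem:lines}(ii) and the bound on the defect,
\begin{equation}\label{eq:err}
(S:p)(Q_8)+\int_{Q_8}|S-S_0|_*^2\lesssim\delta^{1000}.
\end{equation}
If $\eps\ge N^{-1000}$, then $|\Lambda(S)-\Lambda(S_0)|\le1$. Thus $\Lambda=\Lambda(S)$ satisfies
\begin{equation}\label{eq:cases}
\Lambda\ge\delta^{-1000}\ \text{ and }\ \eps\approx1\quad\text{in case (U)},\qquad\Lambda\lesssim1\quad\text{in case (B)}.
\end{equation}

\subsection{Horizontal smoothing}
The next lemma reduces the elastic strain to a single entry.

\begin{lemma}\label{lem:hor}
There are smooth fields $S^\flat=\cof\nabla^2\psi$ and $p^\flat$, obtained by convolving $S$ and $p$ with one probability kernel supported in $B_\delta(0)$, and a polynomial
\[
\psi^0=\tfrac12(\Lambda_0+\Lambda_1y_1)y_2^2+\Lambda_2y_1y_2+\text{affine},
\]
such that the following holds on $Q_4$, with $\tilde\psi=\psi-\psi^0$. There are $v$, $f$ and a constant $\eps_1\approx\eps$ with
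\begin{gather}
Ev=p^\flat-\eps_1\tilde\psi_{22}\,e_1\otimes e_1+f,\label{eq:red}\\
\int S^\flat:p^\flat+\int|S-S^\flat|_*^2\lesssim k^{500},\label{eq:red2}\\
\eps^{-1/2}\|f_{11}\|_{L^2}+\sup_{y_1}\int\big(|f_{12}|+|\partial_1f_{12}|+|f_{22}|\big)\dd y_2\le\delta^{100},\label{eq:red3}\\
\|\tilde\psi\|_{L^2}+\|\tilde\psi_2\|_{L^2}+\eps^{1/2}\|\tilde\psi_{22}\|_{L^2}+\|v\|_{L^2}\lesssim1,\label{eq:red4}\\
|\tilde\psi|+|\nabla\tilde\psi|+|\tilde\psi_{11}|+|\tilde\psi_{12}|+\int|v|\dd y_2\lesssim\delta^{-3}.\label{eq:red5}
\end{gather}
In case {\rm(B)}, $\psi^0=0$ and $\psi$ extends to a convex function on $\R^2$ with $|\nabla\psi|\lesssim1$ and $|\nabla\psi_1|\lesssim\delta^{-1}$.
\end{lemma}

\begin{proof}
After mollifying at a sufficiently small scale, we may assume that $S=\cof\nabla^2\psi$, $p$ and $u$ are smooth. The bounds \eqref{eq:hyp}, \eqref{eq:err} and Lemma \ref{lem:lines}(iii) remain valid on $Q_7$.

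\emph{Step 1: The polynomial.} In case (B) we have $\|\nabla^2\psi\|_{L^1}\lesssim1$. By convexity, after subtracting an affine function, $|\psi|+|\nabla\psi|\lesssim1$ on $Q_7$. We take $\psi^0=0$ and extend $\psi$ by the supremum of its tangent planes.

In case (U) we take $\Lambda_0+\Lambda_1y_1=S^a_{11}$. Let $\chi$ be an even bump function. The moments $\int\chi\tilde\psi\dd y_2$ and $\int\chi'\tilde\psi\dd y_2$ have second derivatives bounded in $L^1$ by $C\int S_{22}$. We choose the remaining coefficients of $\psi^0$ so that both moments are $\lesssim1$.

In both cases, $\|\tilde\psi_{22}\|_{L^1}\lesssim1$ and, on each vertical line,
\begin{equation}\label{eq:vertline}
|\tilde\psi|+|\tilde\psi_2|\lesssim1+\int|\tilde\psi_{22}|\dd y_2 .
\end{equation}
Let $\tilde S=\cof\nabla^2\tilde\psi$. Its integrals against fixed test functions are $\lesssim1$, and it differs from $S-S^a$ by an affine field. Hence $\int|\tilde S|_*^2\lesssim1$. By \eqref{eq:sys}, there is $v$ with
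\[
Ev=p-\mathcal A\tilde S+f^0,\qquad f^0=\mathcal A(S-S_0).
\]
Subtracting a rigid motion, we obtain $\|v\|_{L^2}\lesssim1$.

\emph{Step 2: Horizontal differences.} Here convolutions act in $y_1$. Put
\[
\sigma(z)=\tfrac\delta8(1-|z|/\delta)_+^4,\qquad\rho(z)=\tfrac3{2\delta}(1-|z|/\delta)_+^2,\qquad G=\rho*\psi-\psi=\sigma*\psi_{11}.
\]
Lemma \ref{lem:lines}(iii) gives $0\le G\lesssim\delta$. Moreover, $\cof\nabla^2G=\rho*S-S=\rho*\tilde S-\tilde S$. Thus $\|\Delta G\|_{L^1}\lesssim1$, and integration by parts gives $\|\nabla G\|^2_{L^2(Q_6)}\lesssim\delta$.

Let $M=\cof p$. We have $\sigma'^2=\frac43\sigma\rho$ and $\nabla G=\sigma'*\nabla\psi_1$. The Cauchy--Schwarz inequality for the form $\nabla^2\psi$ therefore yields
\[
\langle M\nabla G,\nabla G\rangle\le\tfrac43\,G\,(\rho*S):p .
\]
Choose $\phi\in C_c^\infty(Q_6)$ with $0\le\phi\le1$, $\phi=1$ on $Q_5$, and $|\nabla\phi|^2\le C\phi$. Put $Z=2\nabla\phi\odot\nabla G+G\nabla^2\phi$. Testing \eqref{eq:comp} with $\phi G$ gives
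\begin{multline*}
\int\phi\,(\rho*S):p+\int\phi\,\mathcal A\tilde S:(\tilde S-\rho*\tilde S)\\
=\int\phi\,S:p-\int M:Z+\int(\mathcal A\tilde S-f^0):\cof Z-\int\phi f^0:(\rho*\tilde S-\tilde S).
\end{multline*}
We have $|M:Z|\le\frac12\phi\,(\rho*S):p+CG\tr p$. The other terms on the right are $\lesssim\delta^{1/2}$. The second term on the left equals
\[
\frac12\iint\phi\,\rho(z)\,|S-\cof\nabla^2\psi^0|_{*,z}^2\dd z\dd y+\frac12\int(\phi-\rho*\phi)|\tilde S|_*^2,
\]
where $|\tilde S|_{*,z}:=|\tilde S(\cdot+ze_1)-\tilde S|_*$, and the last integral has absolute value $\lesssim\delta^2$. Consequently,
\begin{equation}\label{eq:crude}
\int_{Q_5}(\rho*S):p+\int_{Q_5}\int\rho(z)|\tilde S|_{*,z}^2\dd z\lesssim\delta^{1/2}=k^{500}.
\end{equation}

\emph{Step 3: Reduction.} Convolve $\psi,p,v,f^0$ in $y_1$ with a standard even mollifier $\varrho$ at scale $\delta/4$. This leaves $\psi^0$ unchanged. Since $\varrho+\varrho*\varrho\le C\rho$, \eqref{eq:crude} gives \eqref{eq:red2}. The bounds \eqref{eq:red4} and \eqref{eq:red5} follow from Step 1 and \eqref{eq:vertline}.

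Set $\eps_1=\mathcal A_{1111}$ and collect the remaining terms in $f$. Then $f_{11}$ involves only $f^0$, $\tilde\psi_{11}$ and $\tilde\psi_{12}$, so that $\eps^{-1/2}\|f_{11}\|_{L^2}\lesssim\delta^{500}+P^{1/4}\delta^{-3}$. By \eqref{eq:A}, $f_{12}$ and $f_{22}$ are horizontal mollifications of functions with $L^2$ norm $\lesssim P^{1/4}$. Now \eqref{eq:red3} follows from \eqref{eq:tiny}.
\end{proof}

\subsection{Vertical differences}
Let $k^4\le h\le k^{1/2}$. For a box $B\subset Q_2$ with half-thickness $30h$, define
\[
X(B)=\frac1h\iiint\Big(S^\flat(y_1,y_2):p^\flat(y_1,y_2')+\eps\,|S^\flat_{11}(y_1,y_2)-S^\flat_{11}(y_1,y_2')|^2\Big),
\]
where the integral is over all $(y_1,y_2,y_2')$ such that both points lie in $B$. In case (B), let $G=\rho_h*\psi_{22}$, where $\rho_h(z)=\frac1{2h}e^{-|z|/h}$ acts in $y_2$. In case (U), let $G=0$.

\begin{lemma}\label{lem:ver}
There is a measure $\xi_h$ on $Q_2$ with $\xi_h(Q_2)\lesssim h^{3/2}$ such that, for all such boxes,
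\[
X(B)\lesssim\sup_B(1+G)^{1/2}\,\xi_h(B).
\]
\end{lemma}

\begin{proof}
We omit the symbol $\flat$ and put $M=\cof p$. Let $\phi=\chi^8$, where $\chi\in C_c^\infty(Q_3)$, $0\le\chi\le1$, and $\chi=1$ on $Q_2$.

\emph{Step 1: Case {\rm(B)}.} Here $G=h^{-2}(\rho_h*\psi-\psi)$ and
\[
0\le G\lesssim h^{-1},\qquad\int_{Q_3}G\lesssim1,\qquad|G_2|\le G/h,\qquad h^2G_{22}=G-S_{11}.
\]
Put $Y=(\rho_h*S):p\ge0$ and $F=(1+G)^{1/2}$. Denote by $F'=1/(2F)$ and $F''=-1/(4F^3)$ the derivatives with respect to $G$. We test \eqref{eq:comp} with $\phi F$.

We have $h^2M:\nabla^2G=Y-S:p$. Since $\nabla G=\rho_h'*\nabla\psi_2$ and $|\rho_h'|=\rho_h/h$, the Cauchy--Schwarz inequality gives $h^2\langle M\nabla G,\nabla G\rangle\le GY$. Therefore
\[
h^2M:\nabla^2F\ge\frac Y{4F}-S:p,\qquad 2h^2|\langle M\nabla\phi,\nabla F\rangle|\le\frac{\phi Y}{8F}+Ch^2F\tr p .
\]
As $F\lesssim h^{-1/2}$, we conclude from \eqref{eq:red2} that
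\begin{equation}\label{eq:B1}
h^2\int M:\nabla^2(\phi F)\ge\int\frac{\phi Y}{8F}-K^Ch^{3/2}.
\end{equation}

For the elastic term, insert $S_{11}=G-h^2G_{22}$:
\begin{align*}
\int S_{11}(\phi F)_{22}={}&-\int\phi F'(G_2^2+h^2G_{22}^2)+\int\phi|F''|G_2^2\,h^2G_{22}\\
&+\frac23\int\phi_{22}F^3-h^2\int G_{22}(2\phi_2F'G_2+\phi_{22}F).
\end{align*}
Since $h^2G_{22}\le G$ and $|F''|G\le F'/2$, the second integral is at most $\frac12\int\phi F'G_2^2$. By Young's inequality and $h|G_2|\le G$, the second line is at most
\[
\frac{h^2}2\int\phi F'G_{22}^2+C\int_{Q_3}F(1+G+S_{11}),
\]
and the last integral is $\lesssim h^{-1/2}$.

It remains to consider $f$. We have $|(\phi F)_{11}|+|(\phi F)_{12}|\lesssim\delta^{-3}$ and $|(\phi F)_{22}|\lesssim h^{-4}(1+S_{11})$. By \eqref{eq:red3} and \eqref{eq:red4}, the contribution of $f$ is at most $\delta$. Together with \eqref{eq:red} and \eqref{eq:B1}, this shows that
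\[
\xi_h:=F^{-1}\big(Y+\eps h^2G_2^2+\eps(G-S_{11})^2\big)\dd y
\]
has mass $\lesssim h^{3/2}$ on $Q_2$. The bound for $X(B)$ follows from $\rho_h\ge c/h$ on $[-60h,60h]$ and the splitting $S_{11}=G+(S_{11}-G)$.

\emph{Step 2: Case {\rm(U)}.} By \eqref{eq:hyp} and \eqref{eq:cases},
\[
\int p_{11}\lesssim\Lambda^{-1}\le\delta^{1000},\qquad\int|p_{12}|\lesssim\Lambda^{-1/2}.
\]
Also $|\Lambda_1|\lesssim\Lambda^{1/2}$. This follows from $\partial_1S_{11}=-\partial_2S_{12}$ and $\int|S_{12}|\lesssim\Lambda^{1/2}$.

Fix $|z|\le60h$, and write $w^+=w(\cdot+ze_2)$ and $Dw=w^+-w$. Set
\begin{gather*}
\Psi=D\tilde\psi,\qquad\zeta=\int_0^zv_2(\cdot+re_2)\dd r,\qquad E=DEv,\\
X_z=\int\phi\,\big(S^+:p+S:p^++\eps_1\Psi_{22}^2\big).
\end{gather*}
Then $\Psi_{22}=DS_{11}$ and $\|\Psi\|_{L^2}+\|\Psi_2\|_{L^2}+\|\zeta\|_{L^2}\lesssim h$. Moreover,
\[
\zeta_{22}=E_{22},\qquad\zeta_{11}=2\int_0^z\partial_1(Ev)_{12}(\cdot+re_2)\dd r-E_{11}.
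\]
Since $p$ has been mollified horizontally, this gives $\|\zeta_{11}-\eps_1\Psi_{22}\|_{L^1}\lesssim\delta^{100}$. Integrating by parts and using \eqref{eq:red5}, we get
\begin{equation}\label{eq:U1}
\int\chi^6\zeta_1^2\lesssim hX_z^{1/2}+h^2 .
\end{equation}

We test \eqref{eq:comp} for $E$ with $\phi\Psi$. The field $\cof\nabla^2\Psi-DS$ is constant and off-diagonal, with entries $z\Lambda_1$. Its contribution is $\lesssim h^2$, because $|z\Lambda_1\int\phi Dp_{12}|\lesssim h^2$. Using \eqref{eq:red2}--\eqref{eq:red5}, we find
\[
\Big|\int\phi\cof\nabla^2\Psi:E+X_z\Big|\lesssim h^2 .
\]
Next we estimate the terms containing derivatives of $\phi$. Those with $E_{12}$ are at most $\delta$. Those with $E_{11}$ are $\int(2\phi_2\Psi_2+\phi_{22}\Psi)E_{11}$, and they are bounded by $K^C(hX_z^{1/2}+h^2)$. The remaining ones are
\[
\int(2\phi_1\Psi_1+\phi_{11}\Psi)\zeta_{22}=-2\int(\phi_1\Psi)_{22}\,\zeta_1-\int(\phi_{11}\Psi)_{22}\,\zeta .
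\]
By \eqref{eq:U1}, we arrive at
\[
X_z\lesssim h^2+(X_z^{1/2}+h)(h^{1/2}X_z^{1/4}+h).
\]
Young's inequality gives $X_z\lesssim h^2$. We take for $\xi_h$ the average over $|z|\le60h$ of the integrand of $X_z$.
\end{proof}

\subsection{Straight layers}
The last ingredient says that a layer of plastic strain which carries stress must be nearly straight. It converts the vertical information of Lemma \ref{lem:ver} into a bound on averages over a whole box.

\begin{lemma}\label{lem:layer}
Let $S\ge0$ be smooth and divergence free near $\overline{Q_{30}}$, and let $I=(-15,15)$. Let $\bar p\colon\overline I\to\R^{2\times2}_{\rm sym}$ be smooth and positive semidefinite, with $\frac13\le\bar p_{22}\le N^3$ and $\int_I\bar p_{11}\le N^{-50}$. If $N$ is large, there is $|\theta_0|\le N^{-20}$ such that, with $n^0=(-\theta_0,1)$,
\[
\int_{I\times(-21,21)}\Big(\langle Sn^0,n^0\rangle+S_{11}\int_I\bar p_{\theta_0}\Big)\le CN^3\int_{I\times(-30,30)}S:\bar p .
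\]
\end{lemma}

\begin{proof}
Write $\bar p=\bar p_{22}\,n\otimes n+\varsigma\,e_1\otimes e_1$, with $n=(-\theta(y_1),1)$ and $\varsigma\ge0$. Let $\theta_0$ be the mean of $\theta$. After a small shear, we may assume $\theta_0=0$. Put $\vartheta^2=\int_I(\theta^2+\varsigma)$. Then $\vartheta$ is small, and $\int_I\bar p_{11}\le N^3\vartheta^2$.

Define $a$ and $c$, vanishing outside $I$, by
\[
c'=\theta,\qquad a'=\fint_I\big(\tfrac12\theta^2+\varsigma\big)-\tfrac12\theta^2-\varsigma .
\]
Then $|c|\le C\vartheta$, $|a|\le C\vartheta^2$, and $a'+\theta c'\ge\frac12\theta^2+\frac1{60}\vartheta^2-\varsigma$.

Let $\chi\in C_c^\infty(-25,25)$ with $0\le\chi\le1$ and $\chi=1$ on $(-22,22)$, evaluated below at $y_2-c(y_1)$. Test $\operatorname{div}S=0$ with $\chi^2(a,c)$. With $S_{1n}=\langle Se_1,n\rangle$ and $S_{nn}=\langle Sn,n\rangle$, this reads
\[
0=\int\chi^2\big((a'+\theta c')S_{11}+\theta S_{1n}\big)+2\chi\chi'\big((a+\theta c)S_{1n}+cS_{nn}\big).
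\]
Since $S_{1n}^2\le S_{11}S_{nn}$ and $|a+\theta c|\le C(\vartheta+|\theta|)$, Young's inequality yields
\[
\int\chi^2(\theta^2+\vartheta^2)S_{11}\le C\int(S_{nn}+\varsigma S_{11})\le C\int S:\bar p .
\]
To conclude, use $S_{22}\le2S_{nn}+2\theta^2S_{11}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}

\emph{Step 1: Construction.} To \emph{subdivide} a box $\hat B$, we tile the plane by translates of a smaller box and keep the tiles $B$ which meet $(1-1/N)\hat B$. Here $N$ always refers to $R$. Averaging over translations of the tiling, we can arrange that the sets $(1-N^{-1/2})B$ cover $(1-1/N)\hat B$ up to $\pi$-measure $2N^{-1/2}\pi(\hat B)$.

Generation $0$ is obtained by subdividing $R$ into boxes of slope $\theta^*$, half-length $k\ell$, and aspect ratio $N^{200}\alpha$. A box $B$ is \emph{terminal} if one of the following holds:
\[
\text{(a) }s_B>N^{-300}\alpha_B^2,\qquad\text{(b) }P_B\ge N^{-500}\alpha_B^4,\qquad\text{(c) }\alpha_B\le k^2\alpha .
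\]
Otherwise we subdivide it into boxes of slope $\theta_B^*$, half-length $N^{-3}\ell_B$, and aspect ratio $N^{-100}\alpha_B$. By (c), the number of generations is bounded by an absolute constant.

In each subdivision, $30B\subset\hat B$; for the change of slope see \eqref{eq:pyth} and \eqref{eq:sel} below. The dilates within one generation therefore have bounded overlap. Chebyshev's inequality shows that, for any measure $\xi$ and any box $\hat B$ of the construction, its descendants $B$ with
\begin{equation}\label{eq:cheb}
\frac{\xi(30B)}{\pi(B)}>N\frac{\xi(\hat B)}{\pi(\hat B)}
\end{equation}
cover $\pi$-measure at most $C\pi(\hat B)/N$.

As we proceed, we discard the boxes of measure zero and those satisfying \eqref{eq:cheb} in one of the following situations: $\xi=p_{\theta_B}$ and $\hat B$ is the parent; $\xi=\mathfrak m$ and $\hat B=R$; $\xi$ is Lebesgue measure and $\hat B$ is $R$ or the ancestor $B_0$ in generation $0$. Each remaining box satisfies
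\begin{equation}\label{eq:sel}
p_{\theta_B}(30B)\le N^{-99}\alpha_B^2\pi(B),\quad\mathfrak m(30B)\le N^2\pi(B),\quad\lambda_B\ge\frac{\lambda_{B_0}}N\ge\frac\lambda{N^2}.
\end{equation}
In generation $0$ we even have $s_B\le N\alpha^2$, so (a) fails there. The children of $R$ are the remaining terminal boxes.

\emph{Step 2: Proof of {\rm(i)} and {\rm(ii)}.} For a box of generation $j$ put
\[
q=\frac{\alpha_B}\alpha=N^{200-100j},\qquad h=\frac{t_B}t=kN^{200-103j},\qquad\eps_B=\frac{P_B}{\alpha_B^4}=\eps\,h^{21/20}q^{-4}.
\]
In generation $0$ we have $\eps_B\le k$, so no box is terminal there. The number $\eps_B$ grows by a factor at most $N^{400}$ per generation. Hence each child $R'$ has $\eps'\le1$. From $q\ge k^2N^{-100}$ we obtain
\[
k^{3.1}\le h\le k^{0.9},\qquad\ell'\ge k^2\ell .
\]
The lower bound for $h$ in (ii) follows from \eqref{eq:tiny}. In particular $N'\ge N^{1/2}$, and (i) follows from Step 1. The lower bound for $\lambda'$ follows from \eqref{eq:sel}, and Lemma \ref{lem:lines}(i) gives $\lambda'\lesssim\lambda/h$. This proves (ii).

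Since $s'\le N^2$, each of (a), (b), (c) implies $\alpha'\le N^{151}$. Together with \eqref{eq:sel}, this shows that $R'$ is regular.

\emph{Step 3: Selection for a given $S$.} Apply Lemmas \ref{lem:hor} and \ref{lem:ver}, the latter for the thickness $h$ of each generation $j\ge1$. Exclude the boxes satisfying \eqref{eq:cheb} with $\hat B=R$ and $\xi=\xi_h$ or $\xi=S_{11}\dd y$. In case (B), do the same for $\xi=\tr S^\flat\dd y$. We also exclude their descendants. The excluded measure is at most $C\pi(R)/N$. We show that $S$ is strictly controlled in every other child $R'$.

Let $\hat\lambda=\lambda'/\lambda$ and $\hat\lambda_0=\lambda_{B_0}/\lambda$, so that $1\lesssim\hat\lambda_0\lesssim\hat\lambda$. In case (B), convexity gives
\[
\operatorname{osc}_{2B_0}\nabla\psi\lesssim k\fint_{3B_0}\tr S^\flat\lesssim k\hat\lambda_0 .
\]
We have $G=\rho_h'*\psi_2$ and $30R'\subset B_0$. The tail of $\rho_h'$ beyond the thickness of $B_0$ has integral at most $h^{-1}e^{-N^{100}}$. Thus $1+G\lesssim k\hat\lambda_0/h$ on $30R'$. This bound also holds in case (U). By Lemma \ref{lem:ver},
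\begin{equation}\label{eq:gain}
X':=\frac{X(30R')}{|R'|\,\hat\lambda^2h^{21/20}}\lesssim\frac{(k\hat\lambda_0/h)^{1/2}h^{3/2}}{\hat\lambda\,h^{21/20}}\lesssim k^{1/2}h^{-1/20}\le k^{1/3}.
\end{equation}

\emph{Step 4: Conclusion.} We pass to the normalized variables of $R'$, taken with its own slope, so that $R'$ becomes $[-1,1)^2$. The integral defining $X$, taken over $Q_{30}$ with $h=1$ and with $\eps'$ in place of $\eps$, is now at most $CX'$.

Let $\chi\in C_c^\infty(-20,20)$, with $0\le\chi\le1$ and $\chi=1$ on $(-11,11)$, and put $\bar p=\int\chi(y_2)p^\flat\dd y_2$. By \eqref{eq:sel},
\[
\int_{Q_{29}}p^\flat_{11}\le CN^{-99},\qquad\int_{Q_{29}}p^\flat_{22}\le CN^2,\qquad\int_{Q_{29}}|p^\flat_{12}|\le N^{-48}.
\]
Test the compatibility of \eqref{eq:red} with $\varphi(y_1)\chi(y_2)$. Since $\int\chi''=0$, the elastic term involves only the vertical oscillation of $S_{11}^\flat$, which is bounded by \eqref{eq:gain}. The field $f$ is negligible by \eqref{eq:red3}. It follows that $\bar p_{22}$ differs from an affine function by at most $N^{-40}$ on $(-29,29)$. As $\bar p_{22}\ge0$ and $\int_{-2}^2\bar p_{22}\ge4$, we obtain $\frac13\le\bar p_{22}\le N^3$ on $I=(-15,15)$.

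Lemma \ref{lem:layer} therefore applies to $S^\flat$ and $\bar p$, with right-hand side $\lesssim X'$. Integrals of the nonnegative unmollified quantities over $Q_{10}$ are bounded by those of their mollifications over $Q_{11}$. By \eqref{eq:pyth}, both $s'/\alpha'^2$ and the squared distance from $\theta_0$ to the optimal slope are at most $\int_I\bar p_{\theta_0}$. Hence, with $n$ given by the optimal slope and $\Lambda'=\fint_{Q_{10}}S_{11}$,
\begin{equation}\label{eq:C1}
\fint_{Q_{10}}\langle Sn,n\rangle+\Lambda'\frac{s'}{\alpha'^2}\le k^{1/4}.
\end{equation}
This proves (C1).

The function $\int\chi(y_2-\theta_0y_1)S^\flat_{11}\dd y_2$ has second derivative $\int\chi''\langle S^\flat n^0,n^0\rangle\dd y_2$, whose norm in $L^1(I)$ is $\lesssim X'$. Together with the bound on the vertical oscillation, this gives an affine $l(y_1)$ with $\eps'\int_{Q_{10}}|S^\flat_{11}-l|^2\lesssim X'$. We take for $S^a$ the field $\cof\nabla^2\psi^0$ in the variables of $R$, with its first diagonal entry replaced by the function corresponding to $l$. By \eqref{eq:A}, \eqref{eq:red2} and \eqref{eq:red5}, in the original variables,
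\[
\frac1{\lambda'^2P'}\fint_{10R'}|S-S^a|^2\lesssim X'+k^{-10}\big(k^{500}+P^{1/2}\delta^{-6}\big)\lesssim k^{1/3}.
\]
This proves (C2).

For (C3), we distinguish the reasons for which $R'$ is terminal. If (a) holds, then \eqref{eq:C1} gives $\Lambda'\le1$. If (b) holds, then $\alpha'^4\le N'^{1000}P'$. If (c) holds, then $1\ge\eps'\ge\eps k^{-4}$, so $\Lambda\le4$ by \eqref{eq:hyp}. The selection in Step 3 then gives $\Lambda'\lesssim q^2h^{-21/20}\le k^{1/2}$, and again $\Lambda'\le1$. \qed

\section{Absence of diffuse strain}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $p\ne p^j$. The measure $p-p^j$ does not charge $\partial\Omega$. After exchanging the axes if necessary, the density of $p$ satisfies $p_{22}\ge p_{11}$ on a subset of $\Omega\setminus J_u$ of positive $\pi$-measure.

By slicing, the projection of $\pi$ on the first axis has an integrable density. Let $m$ be its maximal function. Choose $H\ge1$ and a point $x_0$ of the above subset which is a $\pi$-density point of $\{x:m(x_1)\le H\}$. We also require $x_0$ to be generic for the differentiation of $p$, $p^j$, $S_0$ and $|S_0|^2$. We will choose $T_*$ large, then $\kappa$ small, and finally the size of the initial box. Constants depending on $T_*$ and $H$ are denoted by $C_*$.

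\emph{Step 1: The initial box.} Let $R_0$ be a box centered at $x_0$, of fixed shape and small size. We define $t_*$ by requiring $P=\kappa^2$ for $R_0$. Then $T\to\infty$ as $R_0$ shrinks, and eventually $N=\kappa^{-2\epsilon}$. Since $\pi$ has positive lower Lebesgue density at $x_0$, there are arbitrarily small sizes for which $\pi(30R_0)\le60^3\pi(\frac12R_0)$.

Suppose first that $x_0$ is a point of the singular part of $p$, or that $S_0(x_0)=0$. Then $\lambda^{-2}\fint_{10R_0}|S_0|^2\to0$. We take slope $0$, and for $\alpha$ a large absolute constant.

Otherwise, the density $p^a(x_0)$ and $S_0(x_0)$ are both nonzero. Fatou's lemma and $(S_0:p)\le\mu$ give $S_0:p^a=0$ a.e. Hence, for some $|\theta|\le1$, $p^a(x_0)$ is a multiple of $(-\theta,1)\otimes(-\theta,1)$, and $S_0(x_0)$ is a multiple of $(1,\theta)\otimes(1,\theta)$. We take this slope and $\alpha=P^{1/4}$.

In both situations we can choose the size so that $R_0$ is regular, $S_0$ is strictly controlled in $R_0$, and
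\begin{equation}\label{eq:root}
\mathfrak m(30R_0)\le C\pi(R_0^\circ),\quad T>\max\{T_*,P^{-80}\},\quad\pi(R_0\cap\{m>H\})\le\tfrac1{10}\pi(R_0^\circ).
\end{equation}

\emph{Step 2: A tree of boxes.} Starting from $R_0$, we apply Proposition \ref{prop:step} repeatedly. We discard each box with $\mathfrak m(R)>N\pi(R)$, and each child in which $S_0$ is not strictly controlled. We stop at boxes with $T\le T_*$, which we call \emph{final}. The tree is finite, and $T\ge T_*^{1/2}$ for all its boxes.

Both $T$ and $P$ are at least halved in each step. Hence, for every $x$,
\begin{equation}\label{eq:sum}
\sum_{R\ni x}N_R^{-1/4}\le C\big(T_*^{-\epsilon/8}+\kappa^{\epsilon/2}\big),
\end{equation}
which is as small as we wish. The boxes discarded because of $\mathfrak m$ are disjoint, so their total measure is at most $\mathfrak m(R_0)/\min N$. The other losses are at most $2\sum_RN_R^{-1/3}\pi(R)$. Thus the final boxes have total $\pi$-measure at least $\frac9{10}\pi(R_0^\circ)$.

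A box with $\lambda t>H$ is contained in $\{m>H\}$. We remove such final boxes. By \eqref{eq:root}, the remaining family $\mathcal R$ has measure at least $\frac45\pi(R_0^\circ)$.

Let $\mathcal R_j$ consist of the boxes of $\mathcal R$ with $2^j\le\lambda<2^{j+1}$. We say that $j$ is \emph{present} in a box $R$ of the tree if $R$ contains a member of $\mathcal R_j$. Multiplying the bounds of Proposition \ref{prop:step}(ii) along a branch, we find
\begin{equation}\label{eq:present}
\tfrac12T^{-1}\le2^j/\lambda\le T^{1+1/200}\qquad\text{if $j$ is present in }R .
\end{equation}

\emph{Step 3: Trial cracks.} For $R\in\mathcal R$, let $\Sigma_R=\{|y_1|\le\frac12,\ y_2=0\}$ in its normalized variables, and put $\beta_R=\lambda t(1-2|y_1|)\le H$. Up to factors $C_*$,
\begin{equation}\label{eq:GR}
\mathcal G_R=\int_{\Sigma_R}\beta_R^2\dd\Hh\quad\text{is comparable to}\quad\lambda^2t^2\ell\quad\text{and to}\quad\lambda t_*\pi(R).
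\end{equation}
For each $j$, Proposition \ref{prop:stress} applied to the segments of $\mathcal R_j$ gives a stress field $S^{(j)}$. Put $\mathcal G^{(j)}=\sum_{\mathcal R_j}\mathcal G_R$ and $\mathfrak n=\sum_j2^{-j}\mathfrak d_{S^{(j)}}$. For small $\kappa$,
\[
\mathfrak n(\Omega)\le C_*\kappa^2t_*\pi(R_0)\le\kappa^{3/2}t_*\pi(R_0).
\]

We now prune the tree again, from the root down. Remove each box with $\mathfrak n(R)>N\kappa^{3/2}t_*\pi(R)$. Among the children of a remaining box $R$, remove those with $\mathfrak n(30R')>N^2\kappa^{3/2}t_*\pi(R')$. These losses are at most $\pi(R_0)/\min N+C\sum_R\pi(R)/N_R$. If $j$ is present in a remaining box, then \eqref{eq:present} and $P=\kappa^{3/2}t_*T^{21/20}$ give
\[
\mathfrak d_{S^{(j)}}(10R)\le2^jN^4\kappa^{3/2}t_*\lambda|R|\le N^4T^{1/200-1/20}\lambda^2P|R|\le T^{-1/40}\lambda^2P|R| .
\]
So $S^{(j)}$ has small defect in $R$.

We also arrange that $S^{(j)}$ is controlled in every remaining box in which $j$ is present. This is automatic if $T\ge P^{-80}$. Indeed, in that case $\fint_{10R}|S^{(j)}-S_0|^2\le\lambda^2P^3$, and $S_0$ is strictly controlled. This covers the root, as well as all children of a box with $T>P^{-320}$.

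If a box has $T\le P^{-320}$, then $N\ge T^{\epsilon/320}$. By \eqref{eq:present}, at most $C\log T\le N^{1/12}$ indices are present in it. We apply Proposition \ref{prop:step}(iii) to each corresponding $S^{(j)}$ and remove the exceptional children. This loses at most $N^{-1/4}\pi(R)$.

By \eqref{eq:sum}, at least half of the measure of $\mathcal R$ survives the second pruning.

\emph{Step 4: Contradiction.} For some $j$ with $\mathcal R_j\ne\emptyset$, the surviving boxes $\mathcal R_j'$ carry at least half of the measure of $\mathcal R_j$. By \eqref{eq:GR}, $\sum_{\mathcal R_j'}\mathcal G_R\ge\mathcal G^{(j)}/C_*$.

The field $S=S^{(j)}$ is controlled in each $R\in\mathcal R'_j$, and there $P\le C_*\kappa^{3/2}t$. Let $\nu$ be the normal to $\Sigma_R$. Lemma \ref{lem:lines}(iii) gives
\[
\lim_{r\to0}\int_{\Sigma_R}\beta_R\langle S^r\nu,\nu\rangle\dd\Hh\le C_*\,\lambda t\,\lambda P\ell\le C_*\kappa^{3/2}\mathcal G_R .
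\]
We sum over $\mathcal R_j'$ and compare with \eqref{eq:large}:
\[
C_*\kappa^{3/2}\mathcal G^{(j)}\ge\frac\kappa{C_*}\mathcal G^{(j)}-C_H\kappa^2\mathcal G^{(j)}.
\]
The constants do not depend on $\kappa$, and $\mathcal G^{(j)}>0$. For small $\kappa$ this is impossible. Hence $p=p^j$.
\end{proof}

\end{document}
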